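# Heat kernels of unimodal Lévy processes without scaling assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove explicit two-sided estimates of the free and Dirichlet heat kernels of every isotropic unimodal Lévy process that is not compound Poisson, and of every symmetric Lévy process with comparable characteristics. We assume no scaling, doubling or smoothness of the Lévy density, and we allow a Gaussian part. The Dirichlet estimates hold for all times in bounded $C^{1,\mathrm{Dini}}$ domains and in half-spaces. The constants are uniform over all isotropic unimodal processes. We also prove the conjecture of Bogdan, Grzywny and Ryznar on the mean exit time of an arbitrary isotropic Lévy process from a ball.

## 1. Introduction

### Previous results

For a Lévy process killed on leaving a smooth domain, one expects the heat kernel to be the free kernel times one explicit boundary factor in each variable. This was proved for Brownian motion by Davies and Zhang (see [Z]) and for isotropic stable processes in [CKS1, BGR1]. Chen, Kim and Song [CKS2] proved it in $C^{1,1}$ sets for exponents $\phi(|\xi|^2)$, where $\phi$ is a complete Bernstein function with scaling indices in $(0,1)$. Later work treated further classes separately:

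- unimodal processes with weak scaling, and related Markov processes [BGR2, BGR3, GKK];
- tempered and truncated stable-like kernels [KK];
- processes of order two or with a Gaussian part [KM, CKS3, Wa];
- processes with a low intensity of small jumps [GRT, CKK].

All these results impose scaling or regularity conditions on the jumps. Without such conditions even the free kernel was not determined. The general bounds of [GRT] for pure-jump unimodal processes read, in the notation below,
$$c\,t\,j(|x|)e^{-Cth(|x|)}\le p_t(x)\le Ct|x|^{-d}K(|x|),$$
and the two sides do not match in general.

Bogdan, Grzywny and Ryznar [BGR4] obtained the boundary decay for unimodal processes under a Harnack-type condition (H) on the derivative of a renewal function. They conjectured that their lower bound for the exit time from a ball holds for all isotropic processes, with a dimensional constant. Boundary decay under Dini-type conditions is known for operators of a fixed order $2s$; see [G, GR] and the references there.

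### The processes and the formula

A *profile* is a number $\sigma\ge0$ together with a nonincreasing, left-continuous $j:(0,\infty)\to[0,\infty)$ satisfying $\int_0^\infty(1\wedge s^2)s^{d-1}j(s)\,ds<\infty$. We exclude the compound Poisson case by requiring $\sigma>0$ or $\int_0^1s^{d-1}j(s)\,ds=\infty$.

For $\Lambda\ge1$, let $\mathcal U(\Lambda)$ be the class of symmetric Lévy processes $X$ in $\mathbb R^d$, $d\ge1$, whose Gaussian covariance $\Sigma$ and Lévy density $\nu$ satisfy, for some profile,
$$\Lambda^{-1}\sigma^2I\le\Sigma\le\Lambda\sigma^2I,\qquad \Lambda^{-1}j(|z|)\le\nu(z)\le\Lambda j(|z|).$$
The class $\mathcal U(1)$ consists of all isotropic unimodal Lévy processes that are not compound Poisson [W]. It contains every subordinate Brownian motion with unbounded exponent. Put
$$M(r)=\sigma^2+(d+2)\int_0^rs^{d+1}j(s)\,ds,\qquad N(r)=(d+2)\int_r^\infty s^{d-1}j(s)\,ds,$$
$$K(r)=M(r)/r^2,\qquad h=K+N,\qquad v=h^{-1/2},\qquad k(r)=r^dj(r).$$
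Define $\theta(t,\ell)=1$ if $tK(\ell)\ge1$, and $\theta(t,\ell)=tk(\ell)$ otherwise. Our estimates use the function
$$\boxed{F(t,r)=\sup\left\{\ell^{-d}e^{-n-th(\ell)}\,\theta(t/n,\ell)^n:\ n\in\{1,2,\dots\},\ \ell>0,\ n\ell\ge r\right\}.}$$
It describes the best way to cover distance $r$ in $n$ steps of length $\ell$, made either by diffusing or by single jumps. For instance, $n\approx1+r^2/t$ produces the Gaussian kernel, $n=1$ produces the stable and geometric stable kernels, and $\ell=1$ produces the Poissonian tails of truncated stable processes.

**Theorem A.** There are $C_1,C_2,C_3$, depending only on $d$ and $\Lambda$, such that the density of every $X\in\mathcal U(\Lambda)$ satisfies, for all $t>0$ and $x\ne0$,
$$C_3^{-1}F(C_1t,C_2|x|)\le p_t(x)\le C_3F(t/C_1,|x|/C_2).$$

### Killed processes

For open $D$, let $\delta_D(x)=\operatorname{dist}(x,D^c)$, let $\tau_D$ be the exit time, and let $p_D$ be the killed transition density. Set
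$$S_x(t)=1\wedge\frac{v(\delta_D(x))}{\sqrt t}.$$

Let $\omega:(0,1]\to(0,\infty)$ be nondecreasing with $\int_0^1\omega(s)\,ds/s<\infty$. We call $D$ an *$(R,\omega)$-Dini set* if every $z\in\partial D$ lies on the boundary of an open half-space $H_z$ such that
$$\operatorname{dist}(y,\partial H_z)\le|y-z|\,\omega(|y-z|/R)\quad\text{whenever }y\in D\triangle H_z,\ 0<|y-z|\le R.$$
We call $D$ *$L$-uniform* if any $x,y\in D$ are joined by a curve of length at most $L|x-y|$ along which $\delta_D$ is at least $L^{-1}$ times the arclength to the nearer endpoint. Every bounded connected $C^{1,\mathrm{Dini}}$ open set has both properties.

**Theorem B.** Let $X\in\mathcal U(\Lambda)$ and let $D$ be an $(R,\omega)$-Dini set. Then
$$\mathbb P_x(\tau_D>t)\asymp S_x(t),\qquad x\in D,\quad 0<t\le v(R)^2,$$
with constants depending only on $d,\Lambda,\omega$. If $D$ is bounded, then $\mathbb E_x\tau_D\asymp v(\delta_D(x))v(R)$, with constants depending also on $\operatorname{diam}(D)/R$.

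**Theorem C.** Let $X\in\mathcal U(\Lambda)$ and let $D$ be an $L$-uniform $(R,\omega)$-Dini set. For $x,y\in D$ with $r=|x-y|>0$,
$$C_3^{-1}e^{-C_3th(R)}F(C_1t,C_2r)\le\frac{p_D(t,x,y)}{S_x(t)S_y(t)}\le C_3e^{-th(R)/C_3}F(t/C_1,r/C_2)$$
in each of the following cases:

1. $t\le Tv(R)^2$, with constants depending only on $d,\Lambda,\omega,L,T$;
2. $D$ is bounded and $t>0$, with constants depending only on $d,\Lambda,\omega,L,\operatorname{diam}(D)/R$;
3. $D$ is a half-space and $t>0$, with $h(R)$ replaced by $0$ and constants depending only on $d,\Lambda$.

The same statement holds with each $F(s,\lambda r)$ replaced by $p_s(\lambda(x-y))$.

The last theorem needs no unimodality.

**Theorem D.** Let $X$ be any isotropic Lévy process with unbounded exponent, covariance $\sigma^2I$ and Lévy measure $\nu$. Put $h(r)=\sigma^2/r^2+\int(1\wedge|z|^2/r^2)\,\nu(dz)$. Then, with constants depending only on $d$,
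$$\mathbb E_x\tau_{B(0,r)}\asymp\big(h(r)\,h(r-|x|)\big)^{-1/2},\qquad |x|<r.$$

The lower bound in Theorem D is the conjecture stated in the introduction of [BGR4].

### Sharpness and method

Brownian motion shows the role of the spatial dilation. The time dilation in the factorization cannot be dropped. Indeed, for the exponent $\log(1+|\xi|^2)$ and $t<d/2$, we have $p_t(z)\asymp|z|^{2t-d}$ near $0$, and Hunt's formula gives $p_D(t,x,y)/p_t(x-y)\to1$ as $y\to x$. A bound $p_D\le CS_xS_y\,p_t(c(x-y))$ would therefore force $\inf_xS_x(t)>0$.

Some boundary regularity is needed too: factorization through survival probabilities fails for $\Delta+\Delta^{\alpha/2}$ in certain Lipschitz domains [Wa]. We do not optimize the dilations or the large-time exponent. In their own settings, some earlier results are more precise in these respects.

We use neither an interior nor a boundary Harnack inequality. For Theorem A we write the Lévy measure as a mixture of nearly uniform measures on balls, as in Khintchine's representation of unimodal laws, and condition on the radii. The lower bounds use classical chaining. For Theorem B we show that the layer between $D$ and its tangent half-space is rarely visited. This is motivated by the Beurling–Dahlberg criterion for minimal thinness.

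## 2. Preliminaries

Until Section 7, $X\in\mathcal U(\Lambda)$. Constants depend on $d$, $\Lambda$ and the stated geometric parameters, never on the profile.

The definitions give $k\le K\le h$ and $h'(r)=-2K(r)/r$. Thus $v$ is an increasing bijection of $(0,\infty)$, and $v(\lambda r)\le\lambda v(r)$ for $\lambda\ge1$. We set $v(0)=0$ and $h(\infty)=0$. The function $\theta$ is at most $1$ and is nondecreasing in $t$.

Let $\mathcal L$ be the generator of $X$. If $|f|\le1$ and $|D^2f|\lesssim r^{-2}$, then $|\mathcal Lf|\lesssim h(r)$. For bounded stopping times $\zeta$, Dynkin's formula therefore gives
$$\mathbb P_x(|X_\zeta-x|\ge r)\lesssim h(r)\,\mathbb E_x\zeta.\tag{2.1}$$
Testing with a bump function shows that the bottom of the Dirichlet spectrum of $B(0,r/2)$ is at most $Ch(r)$. The $L^2$ norm of a symmetric sub-Markov operator is at most its $L^\infty$ norm. By translation invariance,
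$$\mathbb P_x(\tau_{B(x,r)}>t)\ge e^{-Cth(r)}.\tag{2.2}$$

We use three published results.

**Unimodality** [W]. For $X\in\mathcal U(1)$, the variable $X_t$ has a radially nonincreasing density.

**Maximal densities** [BC, Theorem 1]. If $f_1,\dots,f_n$ are probability densities on $\mathbb R^d$, then
$$\|f_1*\dots*f_n\|_\infty^{-2/d}\ge e^{-1}\sum_i\|f_i\|_\infty^{-2/d}.\tag{2.3}$$

**Half-line survival** ([KMR]; [BGR4, Propositions 2.4 and 2.6]). Consider a symmetric real Lévy process that is not compound Poisson, with Gaussian variance $\sigma_1^2$ and Lévy measure $\nu_1$. Put $h_1(r)=\sigma_1^2/r^2+\int(1\wedge u^2/r^2)\,\nu_1(du)$. Then $\mathbb P_x(\tau_{(0,\infty)}>t)\asymp1\wedge(th_1(x))^{-1/2}$, with absolute constants.

Every one-dimensional projection of $X$ has $h_1\asymp h$. Hence, for every half-space $H$,
$$\mathbb P_x(\tau_H>t)\asymp1\wedge\frac{v(\delta_H(x))}{\sqrt t},\qquad \mathbb E_x[\tau_H\wedge t]\lesssim v(\delta_H(x))\sqrt t.\tag{2.4}$$
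Combining (2.4) with Lévy's maximal inequality, the Markov property, and (2.1), respectively, we get
$$\mathbb P_0(|X_t|\le r)\lesssim v(r)/\sqrt t,\tag{2.5}$$
$$\mathbb P_x(\tau_U>t)\lesssim e^{-cth(r)}\quad\text{if }U\text{ lies in a slab of width }r,\tag{2.6}$$
$$\mathbb P_x\big(\tau_H\ge v(r)^2\wedge\tau_{B(x,r)}\big)\lesssim v(\delta_H(x))/v(r).\tag{2.7}$$

To keep track of constants, define for $a>0$
$$F_a(t,r)=\sup\left\{\ell^{-d}e^{-a(n+th(\ell))}\theta(t/(an),\ell)^n:\ n\ell\ge ar\right\}.$$
Then $F_1=F$, and $F_a(t,r)$ is nonincreasing in $a$ and in $r$. Also $F_a(t,r)\le C_ar^{-d}$, and $F_a(ct,cr)\le F_{ac}(t,r)$ for $c\le1$.

**Lemma 2.1.** For $0<a\le b$ there is $C=C(a,b,d)$ such that $F_a(bt/a,Cr)\le CF_b(t,r)$.

*Proof.* Put $\lambda=(b/a)^2$ and $s=t/b$. A term on the left is
$$P=\ell^{-d}e^{-an-bth(\ell)}\theta(\lambda s/n,\ell)^n,\qquad n\ell\ge aCr.$$
For large $C$, all pairs used below are admissible for $F_b(t,r)$. If $n\ge\lambda$, the pair $(\lfloor n/\lambda\rfloor,\ell)$ gives a term at least $P$.

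If $n<\lambda$, then $P\le\ell^{-d}e^{-bth(\ell)}\theta(\lambda s,\ell)$. The pair $(1,\ell)$ suffices when $\theta(\lambda s,\ell)\le\lambda\theta(s,\ell)$. This inequality holds unless $1/\lambda\le sK(\ell)<1$.

In that remaining case let $\ell_0=\ell/\sqrt{2\lambda}$. Let $\ell'$ be the largest point of $[\ell_0,\ell]$ at which $sK\ge1$, or $\ell_0$ if there is none. Integrating $h'$ gives $s(h(\ell')-h(\ell))\le\log(2\lambda)$. Either $\theta(s,\ell')=1$, or $\ell'=\ell_0$ and
$$\ell^2/(2\lambda)\le s(M(\ell)-M(\ell_0))\le sj(\ell_0)\ell^{d+2}.$$
In both cases $\theta(s,\ell')\ge(2\lambda)^{-1-d/2}$, so the pair $(1,\ell')$ suffices. ∎

## 3. The free upper bound

**Proposition 3.1.** The variable $X_t$ has a density, and for some $a=a(d,\Lambda)\in(0,1]$,
$$p^*(t,r):=\operatorname*{ess\,sup}_{|x|\ge r}p_t(x)\lesssim F_a(t,r).$$

*Proof.* **Step 1: conditioning.** Define a measure $m$ on $(0,\infty)$ by $m([s,\infty))=j(s)$. Write $\nu(z)=\kappa(z)j(|z|)$, with $\kappa$ even and $\Lambda^{-1}\le\kappa\le\Lambda$. Construct the jumps up to time $t$ from a Poisson process of pairs $(s_i,z_i)$ with intensity
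$$t\,m(ds)\,\kappa(z)\mathbf 1_{\{|z|\le s\}}\,dz.$$
Call $s_i$ the *range* of the jump $z_i$. The ranges have intensity $t\mu$, where $\mu(ds)\asymp s^dm(ds)$. Put
$$M_0(r)=\sigma^2+\int_{(0,r]}s^2\mu(ds),\qquad N_0(r)=\mu((r,\infty)).$$
By Fubini's theorem, $M(r)=\sigma^2+\int(s\wedge r)^{d+2}m(ds)$ and $N(r)\asymp\int(s^d-r^d)^+m(ds)$. Hence $M_0$ and $N_0$ are finite, and for a small $a\in(0,1]$,
$$aN\le N_0/4,\qquad M(r)\lesssim M_0(r)+r^2N_0(r).\tag{3.1}$$

Let $\mathcal G$ be the $\sigma$-field generated by the ranges, and let $Q=\sigma^2t+\sum s_i^2$. Almost surely $0<Q<\infty$. Given $\mathcal G$, the jumps are independent and symmetric, $|z_i|\le s_i$, and $z_i$ has density at most $Cs_i^{-d}$. By (2.3), the conditional density $f$ of $X_t$ satisfies $f\lesssim Q^{-d/2}$. We claim that, if all ranges are at most $|x|/2$,
$$f(x)\lesssim Q^{-d/2}\,\mathbb P(|X_t|\ge|x|/2\mid\mathcal G).\tag{3.2}$$

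If some $s_i^2>Q/3$, then $f(x)\lesssim s_i^{-d}\,\mathbb P(|X_t-z_i|\ge|x|/2\mid\mathcal G)$. Otherwise, cut the Gaussian term into three independent, identically distributed pieces. The summands can then be divided into two groups, each contributing at least $Q/3$ to $Q$. Their sums $Y_1,Y_2$ have conditional densities $\lesssim Q^{-d/2}$, so
$$f(x)\lesssim Q^{-d/2}\sum_{i=1}^2\mathbb P(|Y_i|\ge|x|/2\mid\mathcal G).$$
In both cases (3.2) follows from $\mathbb P(|Y|\ge u)\le2\mathbb P(|Y+Y'|\ge u)$, valid for independent symmetric $Y,Y'$.

Fix $r>0$ and put $\Phi=F_a(t,r)$. For a constant $A\ge1$ chosen below and almost every $x$ with $|x|\ge2Ar$, we obtain $p_t(x)\lesssim I_1+I_2$, where
$$I_1=\mathbb E[Q^{-d/2};\ \max s_i>r],\qquad I_2=\mathbb E[Q^{-d/2};\ \max s_i\le r,\ |X_t|\ge Ar].$$
It suffices to prove $I_1+I_2\lesssim\Phi$, and then to replace $a$ by $a/(2A)$.

**Step 2: auxiliary bounds.** Let $Q_s=\sigma^2t+\sum_{s_i\le s}s_i^2$. The exponential formula gives $\mathbb Ee^{-\lambda Q_s}\le\exp(-\frac12(\lambda\wedge s^{-2})tM_0(s))$. Integrating against $\lambda^{\beta-1}e^{-\lambda s^2}d\lambda$ yields
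$$\mathbb E(s^2+Q_s)^{-\beta}\lesssim(s^2+tM_0(s))^{-\beta},\qquad\beta\in\{d/2,d\}.\tag{3.3}$$
By (3.1), $s^2+tM(s)\lesssim(s^2+tM_0(s))(1+tN_0(s))$. Therefore
$$g(s):=e^{-tN_0(s)/2}(s^2+tM_0(s))^{-d/2}\lesssim e^{-atN(s)}(s^2+tM(s))^{-d/2}.$$

Let $s\ge r$. If $tK(s)\ge1$, put $\ell=\sqrt{tM(s)}\ge s$. Then $tK(\ell)\ge1$ and $th(\ell)\le1+tN(s)$, so the pair $(1,\ell)$ gives
$$g(s)\lesssim\Phi.\tag{3.4}$$
If $tK(s)<1$, then $th(s)\le1+tN(s)$. Using the pair $(1,s)$ for the first inequality, we get
$$tj(s)\lesssim e^{tN_0(s)/4}\Phi,\qquad g(s)\lesssim s^{-d}e^{-ath(s)}.\tag{3.5}$$

**Step 3: the term $I_1$.** The law $\pi$ of the largest range has distribution function $e^{-tN_0(s)}$. Consequently
$$\int e^{tN_0/2}\,d\pi\le2,\qquad \pi(ds)\le te^{-tN_0(s)}\mu(ds)\quad\text{on }(0,\infty).$$
Given that the largest range is $s$, we have $Q\ge s^2$, and $Q$ stochastically dominates $Q_s$. By (3.3),
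$$I_1\lesssim\int_{(r,\infty)}g(s)e^{tN_0(s)/2}\,\pi(ds).$$
By (3.4), the set where $tK\ge1$ contributes $\lesssim\Phi$. Divide the rest into the sets
$$E_i=\{s>r:\ tK(s)<1,\ i\le tN_0(s)<i+1\},\qquad i\ge0.$$
The integrand is at most $s^{-d}$. By (3.5), the contribution of $E_i$ is at most a constant times
$$e^{-i}t\,m(E_i)\le e^{-i}\sup_{E_i}tj\lesssim e^{-3i/4}\Phi.$$
Thus $I_1\lesssim\Phi$.

**Step 4: the term $I_2$.** Let $Y$ be $X_t$ with all jumps of range greater than $r$ deleted. Hoeffding's inequality gives $\Pi:=\mathbb P(|Y|\ge Ar\mid\mathcal G)\lesssim e^{-cr^2/Q_r}$. Hence $Q_r^{-d/2}\Pi^{1/2}\lesssim(r^2+Q_r)^{-d/2}$. By Cauchy–Schwarz and (3.3),
$$I_2=e^{-tN_0(r)}\mathbb E[Q_r^{-d/2}\Pi]\lesssim g(r)\,\mathbb P(|Y|\ge Ar)^{1/2}.\tag{3.6}$$
By (3.4), we may assume $tK(r)<1$.

Let $n_0\in[2,\infty]$ be the first integer $n$ with $tK(r/n)\ge n$, and put
$$J=\min_{n\le n_0}\ n\log\frac{e}{\theta(t/n,r/n)}.$$
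Then $1\le J\le n_0$. Also $J<\infty$: if $n_0=\infty$, then $\sigma=0$, so $j>0$ near zero.

For $r/n_0\le u\le r$ there is an integer $1\le i<n_0$ with $r/(2i)\le u\le r/i$. Since $M$ is nondecreasing,
$$tK(u)\le4tK(r/i)\le4r/u.\tag{3.7}$$
Thus $th(r/n)\le th(r)+8n$ for $n\le n_0$. A minimizer $n$ in the definition of $J$ satisfies $n\le J$. The pair $(n,r/n)$ and (3.5) now give
$$\Phi\ge r^{-d}e^{-ath(r)}e^{-9J}\gtrsim g(r)e^{-9J}.\tag{3.8}$$

Put $\lambda=J/(2r)$ and $u_0=r\wedge\lambda^{-1}$. For a unit vector $\xi$,
$$\log\mathbb Ee^{\lambda\xi\cdot Y}\lesssim t\lambda^2M(u_0)+\int_{u_0}^re^{\lambda u}\,tk(u)\,\frac{du}u.$$
The first term is at most $tK(u_0)\le4J$, by (3.7). For $u_0<u\le r$, the integer $n=\lceil r/u\rceil$ satisfies $n\le2r/u<J\le n_0$. The definition of $J$ then gives
$$tk(u)\le2^dtk(r/n)\le2^dne^{1-J/n}\lesssim(r/u)e^{-\lambda u}.$$
So the integral is also $\lesssim J$. By Chernoff's bound,
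$$\mathbb P(|Y|\ge Ar)\le2d\exp\big(CJ-AJ/(2\sqrt d)\big)\le2d\,e^{-18J}$$
for large $A=A(d,\Lambda)$. Now (3.6) and (3.8) give $I_2\lesssim\Phi$. ∎

**Versions of the densities.** Since $X_t$ has a density, $x\mapsto\mathbb P_x(X_t\in\cdot)$ is continuous in total variation. So is $x\mapsto\mathbb P_x(X_t\in\cdot,\ \tau_D>t)$ on $D$. Indeed, suppressing the killing during $[0,s]$ makes this map continuous, and changes it by at most $\mathbb P_x(\tau_D\le s)$, which tends to zero locally uniformly.

If $f_t(x,\cdot)$ is a density of this measure, then $p_D(t,x,y)=\int f_{t/2}(x,z)f_{t/2}(y,z)\,dz$ is a symmetric transition density. By Proposition 3.1, $f_{t/2}(x,z)$ is bounded where $|x-z|$ is bounded below. Hence $p_D(t,\cdot,\cdot)$ is continuous off the diagonal. We always use this version, so it suffices to prove bounds for almost every $y$.

## 4. Lower bounds

Let $T_\rho=\inf\{t\ge0:\delta_D(X_t)\ge\rho\}$. In this section $D$ has the following *entrance property* at a scale $R\in(0,\infty]$.

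**(E)** For each $\Lambda$ there are $\varepsilon,c\in(0,1)$ such that, for all $X\in\mathcal U(\Lambda)$, $x\in D$, finite $\ell\le R$, and $\rho>0$ with $v(\rho)\le\varepsilon v(\ell)$,
$$\mathbb P_x\big(T_\rho<\tau_{D\cap B(x,\ell)}\wedge v(\ell)^2\big)\ge c\Big(1\wedge\frac{v(\delta_D(x))}{v(\rho)}\Big).$$

This is trivial for $D=\mathbb R^d$ and $R=\infty$, where $T_\rho=0$ and $S_x\equiv1$. We prove it for Dini sets in Section 6.

Property (E) implies that, for all $t,\ell>0$,
$$\mathbb P_x(\tau_{D\cap B(x,\ell)}>t)\gtrsim S_x(t)e^{-Cth(\ell\wedge R)}.\tag{4.1}$$
To see this, apply (E) with radius $\ell'=(\ell\wedge R)/2$ and with $v(\rho)=\varepsilon(v(\ell')\wedge\sqrt t)$. Then use (2.2) to keep the process within distance $\rho$ of $X_{T_\rho}$ for a further time $t$.

Next, if $0<|x-y|\le\ell/2$, then
$$p_D(t,x,y)\gtrsim tj(\ell)S_x(t)S_y(t)e^{-Cth(\ell\wedge R)}.\tag{4.2}$$
Indeed, split off from $X$ a compound Poisson process with Lévy density $(2\Lambda)^{-1}j(\ell)\mathbf 1_{B(0,\ell)}$. Its rate is $\lesssim h(\ell)$. The remainder $X'$ belongs to $\mathcal U(2\Lambda)$ with the same profile. Keeping only paths with exactly one of the split-off jumps, and using symmetry, we get
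$$p_D(t,x,y)\gtrsim e^{-Cth(\ell)}j(\ell)\int_0^t\mathbb P'_x(\tau_{D\cap B(x,\ell/4)}>s)\,\mathbb P'_y(\tau_{D\cap B(y,\ell/4)}>t-s)\,ds.$$
Now apply (4.1) to $X'$.

For the rest of this section $D$ is also $L$-uniform, and $r=|x-y|>0$.

**Lemma 4.1 (chains of jumps).** If $n\ell\ge8Lr$, then
$$p_D(t,x,y)\gtrsim S_x(t)S_y(t)\,\ell^{-d}e^{-C(n+th(\ell\wedge R))}\big(1\wedge(tk(\ell)/n)\big)^n.$$

*Proof.* If $r\le\ell/2$, use (4.2). Otherwise $n\ge4$. Take a uniform curve from $x$ to $y$ and remove arcs of length $\ell/8$ from both ends. Place $n-1$ equally spaced points on the remaining arc, including its endpoints. Their spacing is at most $\ell/4$.

On the balls of radius $\ell/(16L)$ about these points we have $\delta_D\ge\ell/(16L)$. For $z$ in such a ball, the inequality $1\wedge u^{-1}\ge e^{-u}$ gives $S_z(t/n)^2\ge e^{-Cth(\ell)/n}$. Apply Chapman–Kolmogorov over these balls, and use (4.2) for each of the $n$ steps of duration $t/n$. The result is the lower bound
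$$S_x(t)S_y(t)\,(ctj(\ell)/n)^n(c\ell^d)^{n-1}e^{-Cth(\ell\wedge R)}.\qquad∎$$

**Lemma 4.2 (diffusive chains).** There are $c_0\in(0,1)$ and $C_0$ such that, if $\ell\le c_0R$ and $tK(\ell)\ge C_0(1+r/\ell)$, then
$$p_D(t,x,y)\gtrsim S_x(t)S_y(t)\,\ell^{-d}e^{-Cth(\ell)}.$$

*Proof.* Let $Y$ be $X$ with its jumps longer than $\ell$ removed. Then $p_D\ge e^{-Cth(\ell)}p^Y_D$. The process $Y$ belongs to $\mathcal U(\Lambda)$ with profile $(\sigma,j\mathbf 1_{(0,\ell]})$. Put $t_0=1/K(\ell)$. We have $v_Y\ge v$, and $v_Y(u)=(u/\ell)\sqrt{t_0}$ for $u\ge\ell$.

*One step.* Write $Y=Y^0+Y'$ with independent summands, where $Y^0$ is isotropic with covariance $\sigma^2I/(2\Lambda)$ and radial Lévy density $j\mathbf 1_{(0,\ell]}/(2\Lambda)$. For $s\in[t_0,2t_0]$,
$$\mathbb E|Y^0_s|^2\asymp\ell^2,\qquad\mathbb E|Y^0_s|^4\lesssim\ell^4.$$
The Paley–Zygmund and Chebyshev inequalities give $\mathbb P(2\eta\ell\le|Y^0_s|\le C\ell)\gtrsim1$ for a constant $\eta\in(0,1)$. By unimodality, the density of $Y^0_s$ is $\gtrsim\ell^{-d}$ on $B(0,2\eta\ell)$. Applying (2.2) to $Y'$, we get $p^Y_s\gtrsim\ell^{-d}$ on $B(0,\eta\ell)$.

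Proposition 3.1 gives $p^Y_u(z)\lesssim|z|^{-d}$ for all $u$. So the subtracted term in Hunt's formula
$$p_D^Y(s,z,w)=p^Y_s(w-z)-\mathbb E_z[p^Y_{s-\tau_D}(w-Y_{\tau_D});\ \tau_D<s]$$
is $\lesssim\delta_D(w)^{-d}$. Hence there is a constant $A\ge1$ such that
$$p_D^Y(s,z,w)\gtrsim\ell^{-d}\quad\text{if }s\in[t_0,2t_0],\ \delta_D(w)>A\ell,\ 0<|z-w|<\eta\ell.\tag{4.3}$$

*Entrance.* Put $\rho=8LA\ell$, $\ell_1=\rho/\varepsilon$ and $t_1=v_Y(\ell_1)^2\asymp t_0$. Choose $c_0$ so that $\ell_1\le R$. By (E) and (2.2) for $Y$, and since $t\ge t_0$,
$$\mathbb P_x^Y\big(\tau_D>t_1,\ \delta_D(Y_{t_1})\ge\rho/2,\ |Y_{t_1}-x|\le2\ell_1\big)\gtrsim S_x(t).\tag{4.4}$$
The same holds for $y$.

*Chaining.* Let $z,w$ be endpoints allowed by (4.4) for $x,y$, respectively. A uniform curve joining them has length at most $L(r+4\ell_1)$, and $\delta_D\ge\rho/(4L)=2A\ell$ along it. Let $n=\lfloor(t-2t_1)/t_0\rfloor$. For large $C_0$ we have $tK(\ell)/2\le n\le th(\ell)$, and the curve has length at most $n\eta\ell/3$.

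Chaining (4.3) through balls of radius $\eta\ell/3$ along the curve gives $p_D^Y(t-2t_1,z,w)\ge\ell^{-d}e^{-Cn}$. Combine this with (4.4) at both ends. ∎

**Proposition 4.3.** There is a constant $b\ge1$ such that, for all $t>0$,
$$p_D(t,x,y)\gtrsim S_x(t)S_y(t)e^{-Cth(R)}F_b(t,r).$$

*Proof.* Take $b$ large, and consider the term of $F_b$ given by a pair with $n\ell\ge br$. Put $\ell_0=c_0R$.

If $tK(\ell)<bn$, use Lemma 4.1 and $h(\ell\wedge R)\le h(\ell)+h(R)$. If $tK(\ell)\ge bn$ and $\ell\le\ell_0$, use Lemma 4.2.

Suppose finally that $tM(\ell)\ge bn\ell^2$ and $\ell>\ell_0$. It suffices to prove $p_D\gtrsim S_xS_y\,\ell^{-d}e^{-Cth(R)}$. If $tM(\ell_0)\ge bn\ell^2/2$, then $tK(\ell_0)\ge(b/4)(1+r/\ell_0)$, and Lemma 4.2 applies at scale $\ell_0$. Otherwise
$$(d+2)\int_{\ell_0}^\ell tsk(s)\,ds\ge bn\ell^2/2,$$
so $tsk(s)\ge2n\ell$ for some $s\in[\ell_0,\ell]$. Then $n'=\lceil n\ell/s\rceil$ satisfies $n'\le tk(s)\lesssim th(R)$. Lemma 4.1 with the pair $(n',s)$ gives the required bound. ∎

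**Proof of Theorem A.** Combine Proposition 3.1, Proposition 4.3 for $D=\mathbb R^d$, and Lemma 2.1. ∎

## 5. From exit times to upper bounds

Let $X^0\in\mathcal U(1)$ have the same profile as $X$. By Propositions 3.1 and 4.3 and Lemma 2.1, there are constants $C,C'$ such that the radial density $q$ of $Z_t=C'X^0_{t/C}$ satisfies
$$p^*(t,r)\lesssim q(t,r)\lesssim F_a(t,r)\tag{5.1}$$
for a small constant $a$. The bounds (2.2) and (2.5) hold for $Z$ as well. Since $q(t,\cdot)$ is nonincreasing, for $\lambda\ge1$ we have
$$q(s,r)\,\mathbb P(|Z_u|\le r/2)\le q(s+u,r/2),\qquad \mathbb P(|X_u|\le\lambda r)\lesssim\lambda^d\,\mathbb P(|Z_u|\le r).\tag{5.2}$$

**Proposition 5.1.** Let $D$ be any open set and $t>0$. Suppose that $\mathbb E_x[\tau_D\wedge s]\le\beta(x)\sqrt s$ for all $x\in D$ and $s\le t$. Put $B_x=1\wedge(\beta(x)/\sqrt t)$. Then
$$p_D(t,x,y)\lesssim\big(B_x\mathbb P_y(\tau_D>t/2)+B_y\mathbb P_x(\tau_D>t/2)\big)\,q(t/4,|x-y|/128).$$
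In particular, $p_D(t,x,y)\lesssim B_xB_y\,q(t/4,|x-y|/128)$.

*Proof.* Fix $x$, write $\beta=\beta(x)$, and put $\Gamma_x(u,r)=\sup_{|y-x|\ge r}p_D(u,x,y)$ for $u\le t$. Markov's inequality gives $\mathbb P_x(\tau_D>u)\le\beta/\sqrt u$.

Suppose first that $uh(r)\le1$. We use the exit decomposition of [BGR1, CKS2]. Let $U=D\cap B(x,r/2)$. For almost every $y$ with $|y-x|\ge r$,
$$p_D(u,x,y)=\mathbb E_x[p_D(u-\tau_U,X_{\tau_U},y);\ \tau_U<u,\ X_{\tau_U}\in D].$$
By (2.1), the event has probability $\lesssim h(r)\beta\sqrt u\le\beta/\sqrt u$. If $X_{\tau_U}\notin B(y,r/4)$, the integrand is $\lesssim q(u,r/8)$, by (5.1), (5.2) and (2.2).

By the Lévy system, exits into $B(y,r/4)$ contribute at most $\Lambda j(r/4)\beta\sqrt u$. Moreover $uj(r/4)\lesssim q(u,r/8)$, by (4.2) in $\mathbb R^d$. Hence
$$\Gamma_x(u,r)\lesssim\beta u^{-1/2}q(u,r/8)\qquad\text{if }uh(r)\le1.\tag{5.3}$$

For any $0<s<u$, split the Chapman–Kolmogorov integral according to whether the intermediate point is within $r/2$ of $y$. This gives
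$$\Gamma_x(u,r)\le\mathbb P_x(\tau_D>s)\,p^*(u-s,r/2)+\Gamma_x(s,r/2)\,\mathbb P(|X_{u-s}|\le r/2).\tag{5.4}$$
If $uh(r)>1$, take $s=v(r/2)^2$. By (5.2), the first term is $\lesssim\beta s^{-1/2}q(u,r/4)$. By (5.3) and (5.2), the second is at most a constant times
$$\beta s^{-1/2}q(s,r/16)\,\mathbb P(|Z_{u-s}|\le r/32)\le\beta s^{-1/2}q(u,r/32).$$
Thus, for all $u\le t$,
$$\Gamma_x(u,r)\lesssim\frac{\beta}{\sqrt u\wedge v(r)}\,q(u,r/32).$$

Insert this into (5.4) with $s=u/2$. The concentration bound (2.5) supplies the factor $1\wedge(v(r)/\sqrt u)$, so $\Gamma_x(u,r)\lesssim\beta u^{-1/2}q(u/2,r/64)$. Also, (5.4) directly gives $\Gamma_x(u,r)\lesssim q(u/2,r/2)$. Hence $\Gamma_x(t/2,r/2)\lesssim B_x\,q(t/4,r/128)$.

Finally, with $r=|x-y|$,
$$p_D(t,x,y)\le\mathbb P_x(\tau_D>t/2)\,\Gamma_y(t/2,r/2)+\mathbb P_y(\tau_D>t/2)\,\Gamma_x(t/2,r/2).\qquad∎$$

**Corollary 5.2.** The Green function of $H=\{y_d>0\}$ satisfies
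$$G_H(x,y)\lesssim\frac{v(x_d)v(y_d)}{|x-y|^d},\qquad\int_{B(x,r)}G_H(x,y)\,dy\lesssim v(x_d)v(r).$$

*Proof.* By (2.4), Proposition 5.1 applies for all $t$, with $\beta(x)=Cv(x_d)$. Let $\psi$ be the exponent of $Z$, and let $\xi$ be a standard Gaussian vector. Using monotonicity of $q$ and $\psi(2\xi)\le4\psi(\xi)$, we get
$$r^dq(t,r)\lesssim\mathbb E\big[e^{-|Z_t|^2/(2r^2)}-e^{-2|Z_t|^2/r^2}\big]\le\mathbb E\big[e^{-t\psi(\xi/r)}-e^{-4t\psi(\xi/r)}\big].$$
Frullani's integral gives $\int_0^\infty q(t,r)\,dt/t\lesssim r^{-d}$. This proves the first bound.

By (2.5) for $Z$, the second quantity is at most a constant times
$$\int_0^\infty\Big(1\wedge\frac{v(x_d)}{\sqrt t}\Big)\Big(1\wedge\frac{v(x_d+r)}{\sqrt t}\Big)\Big(1\wedge\frac{v(r)}{\sqrt t}\Big)dt.$$
Split the integral at $v(x_d+r)^2$ and use $v(x_d+r)\le2\max(v(x_d),v(r))$. ∎

## 6. Dini boundaries

Write $T_A$ for the entrance time of a closed set $A$, and keep $H=\{y_d>0\}$.

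**Lemma 6.1 (thin layers).** Let $x=\delta e_d$ with $\delta>0$. Let $0<a\le r/100$ and $A=\{y:r/2\le|y|\le r,\ |y_d|\le a\}$. Then
$$v(a)\,\mathbb P_x(T_A\le\tau_H)\lesssim\frac ar\,v(\delta).$$

*Proof.* Let $A'$ and $A''$ be the $a$- and $2a$-neighbourhoods of $A$. They have volume $\lesssim ar^{d-1}$ and distance at least $0.47r$ from $x$. Choose a smooth $f$ supported in $A'$, with $0\le f\le1$, $f=1$ on $A$, and $|D^2f|\lesssim a^{-2}$. Dynkin's formula gives
$$\mathbb P_x(T_A\le\tau_H)\le\int_HG_H(x,w)(\mathcal Lf)^+(w)\,dw,$$
and we have
$$(\mathcal Lf)^+(w)\lesssim h(a)\mathbf 1_{A''}(w)+\int_{A'}j(|w-y|)\mathbf 1_{\{|w-y|\ge a\}}\,dy.$$

On $B(x,r/4)$ this is $\lesssim ar^{d-1}j(r/5)\lesssim(a/r)h(r)$. By Corollary 5.2, that ball contributes $\lesssim(a/r)v(\delta)/v(r)\le(a/r)v(\delta)/v(a)$.

Outside the ball, $G_H(x,w)\lesssim r^{-d}v(\delta)v(w_d)$. We have $w_d\le3a$ on $A''$, and $w_d\le3|w-y|$ in the last integral. So the remaining contribution is at most a constant times
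$$\frac ar\,v(\delta)\Big(v(a)h(a)+\int_{|z|\ge a}v(|z|)j(|z|)\,dz\Big).$$
Since $v\le N^{-1/2}$, the integral is $\lesssim\int_a^\infty N^{-1/2}(-dN)=2N(a)^{1/2}\le2/v(a)$. ∎

Now let $D$ be an $(R,\omega)$-Dini set. For $\eta\in(0,1/2]$ and $i\ge0$, put
$$r_i=2^{-i}\eta R,\qquad a_i=4r_i\,\omega(2r_i/R),\qquad\gamma=\sum_{i\ge0}a_i/r_i.$$
The Dini condition gives $\gamma\to0$ as $\eta\to0$. We will fix $\eta=\eta(d,\Lambda,\omega)$ small, with $\gamma\le1/100$.

Given $x\in D$, write $\delta=\delta_D(x)$. Choose coordinates in which a nearest boundary point is $0$ and $H_0=H$. Since $B(x,\delta)\subset D$ and $\omega(0+)=0$, we have $x=\delta e_d$. Let $A_i$ be the set in Lemma 6.1 with parameters $r_i,a_i$. Then
$$\sum_iv(a_i)\,\mathbb P_x(T_{A_i}\le\tau_H)\le C\gamma\,v(\delta),\qquad C=C(d,\Lambda).\tag{6.1}$$

The sets $D$ and $H$ agree on $\{|w|\le2r_i,\ |w_d|>a_i/2\}$. For $r_i/2\le|y|\le r_i$, this has two consequences.

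- **(a)** If $y\in D\setminus H$, then $y\in A_i$. Also $\delta_D(y)\le a_i$, because $(y_1,\dots,y_{d-1},-a_i)\notin D$.
- **(b)** If $y\in H\setminus A_i$, then $B(y,y_d/2)\subset D$.

**Proposition 6.2.** For all $x\in D$ and $t>0$,
$$\mathbb E_x[\tau_D\wedge t]\lesssim v(\delta_D(x))\big(\sqrt t+t/v(R)\big).$$

*Proof.* Define a *step* from $x$ as follows. If $\delta\le r_0/2$, run the process until $\zeta=\tau_H\wedge\tau_{B(x,r_0/2)}$. Call the step *long* if $\zeta=\tau_{B(x,r_0/2)}$, and *short* otherwise. If $\delta>r_0/2$, set $\zeta=0$ and call the step long. By (2.4) and (2.7),
$$\mathbb E_x[\zeta\wedge t]\lesssim v(\delta)\sqrt t,\qquad\mathbb P_x(\text{long})\lesssim v(\delta)/v(R).\tag{6.2}$$
A short step ends in $B(0,r_0)\setminus H$. By (a) and (6.1), for small $\eta$,
$$\mathbb E_x[v(\delta_D(X_\zeta));\ \text{short}]\le v(\delta)/2.$$

Repeat the construction from each endpoint, choosing nearest boundary points measurably. Stop when a step is long or ends outside $D$. Let $W_n$ be the value of $v\circ\delta_D$ at the start of step $n+1$, or $0$ if that step is not taken. Then $\mathbb E_xW_n\le2^{-n}v(\delta)$, so $W_n\to0$ almost surely.

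If no step is long, then $\tau_D$ is at most the total duration of the steps. This is clear if there are finitely many steps or the total duration is infinite. Otherwise, quasi-left-continuity and $W_n\to0$ show that the process is in $D^c$ at the limiting time. Thus, writing $\zeta_n$ for the durations,
$$\tau_D\wedge t\le\sum_n(\zeta_n\wedge t)+t\,\mathbf 1_{\{\text{some step is long}\}}.$$
Apply (6.2) at each step and sum the geometric series. ∎

**Proposition 6.3.** The set $D$ has property (E) at scale $R$, with constants depending only on $d,\Lambda,\omega$.

*Proof.* We may assume $\delta<\rho$, since otherwise $T_\rho=0$. Let $T^*$ be the entrance time of $\{y_d\ge2\rho\}$. The strong Markov property and (2.4) give
$$\mathbb P_w(T^*<\tau_H)\lesssim\mathbb P_w(\tau_H>v(\rho)^2)\lesssim v(w_d)/v(\rho),\qquad w\in H.\tag{6.3}$$
By (2.4), (2.6) and the Markov property at time $v(\rho)^2$, we have $\mathbb E_x[T^*\wedge\tau_H]\lesssim v(\delta)v(\rho)$. Taking $u$ to be a large constant multiple of $v(\rho)^2$, we obtain
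$$\mathbb P_x(T^*<\tau_H)\ge\mathbb P_x(\tau_H>u)-u^{-1}\mathbb E_x[T^*\wedge\tau_H]\ge c_1\frac{v(\delta)}{v(\rho)},$$
where $c_1=c_1(d,\Lambda)>0$.

Put $\ell'=\eta\ell/2\le r_0/2$. For $\varepsilon<\eta/2$ we have $\rho<\ell'$. We remove two events from $\{T^*<\tau_H\}$.

The first is that $T_{A_i}\le T^*<\tau_H$ for some $i$. By (6.3) at time $T_{A_i}$ and (6.1), its probability is at most $C\gamma\,v(\delta)/v(\rho)$.

The second is that $\tau_H\ge v(\ell')^2\wedge\tau_{B(x,\ell')}$. By (2.7), its probability is at most $C(\varepsilon/\eta)\,v(\delta)/v(\rho)$.

Choose $\eta$ and then $\varepsilon$ so that the remaining event has probability at least $c_1v(\delta)/(2v(\rho))$. On that event $T^*<v(\ell)^2\wedge\tau_{B(x,\ell)}$, and the path stays in $(H\cap B(0,r_0))\setminus\bigcup_iA_i$ throughout $[0,T^*]$. By (b), it stays in $D$ and $\delta_D(X_{T^*})\ge\rho$. This proves (E). ∎

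**Proof of Theorem B.** The upper bound for the survival probability follows from Proposition 6.2 and Markov's inequality. The lower bound is (4.1) with $\ell=R$.

If $D$ is bounded, use the Markov property at time $v(R)^2$ and (2.6). After absorbing a factor $\sqrt{th(R)}$ into the exponential, we get
$$\mathbb P_x(\tau_D>t)\lesssim S_x(t)e^{-cth(R)},\qquad t>0.\tag{6.4}$$
Integrating the upper and lower bounds in $t$ gives the estimate of $\mathbb E_x\tau_D$. ∎

**Proof of Theorem C.** Proposition 5.1 applies with $\beta=Cv\circ\delta_D$. This follows from Proposition 6.2 in case 1 and from (6.4) in case 2. In case 2, (6.4) also supplies the exponential factor. Together with (5.1) and Propositions 4.3 and 6.3, this gives, for a large constant $b$,
$$e^{-Cth(R)}F_b(t,r)\lesssim\frac{p_D(t,x,y)}{S_x(t)S_y(t)}\lesssim e^{-cth(R)}F_{1/b}(t,r).$$
Lemma 2.1 converts these bounds into the stated ones. Since $F_b(t,|z|)\lesssim p_t(z)\lesssim F_{1/b}(t,|z|)$ for large $b$, the same lemma gives the version with $p$.

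A half-space is uniform, and it is $(R,\omega)$-Dini for every $R$ with $\omega(s)=s$. Thus case 3 follows from case 1 by letting $R\to\infty$. ∎

## 7. Proof of Theorem D

The upper bound and the case $d=1$ are in [BGR4, Section 2]. Let $d\ge2$, and rescale the process so that $r=1$. Write $B=B(0,1)$.

We use the following facts from the same section. The ladder-height renewal function $V$ of a coordinate of $X$ is continuous, nondecreasing and subadditive. It vanishes on $(-\infty,0]$ and is harmonic on $(0,\infty)$ for that coordinate. With dimensional constants, $V\asymp h^{-1/2}$ and $\mathbb E_0\tau_{B(0,s)}\asymp V(s)^2$.

We use the barrier $V\circ\delta_B$ of [BGR4]. The new point is that, after averaging over spheres, subadditivity alone controls the curvature error.

First, we claim that
$$\sigma+\int(1\wedge|z|)V(|z|)\,\nu(dz)\lesssim1/V(1).\tag{7.1}$$
Put $M_1(s)=\sigma^2+\int_{|z|\le s}|z|^2\nu(dz)$ and $N_1(s)=\nu(|z|\ge s)$. Then $V(s)\lesssim sM_1(s)^{-1/2}$ and $V(s)\lesssim N_1(s)^{-1/2}$. So the integral in (7.1) is at most a constant times
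$$\int_{(0,1]}\frac{dM_1}{\sqrt{M_1}}+\int_{(1,\infty)}\frac{-dN_1}{\sqrt{N_1}}\le4\sqrt{h(1)}.$$
Since also $\sigma\le\sqrt{h(1)}$, the claim follows.

Let $W(u)=\int V(u+s)\chi(s)\,ds$, where $\chi$ is a smooth probability density supported in $(0,\eta)$. Then $W$ is smooth, nondecreasing and harmonic on $(0,\infty)$, and
$$V(u)\le W(u)\le V(u+\eta),\qquad W(u+s)-W(u)\le V(s).$$
In particular $W'\lesssim1/\sigma$ if $\sigma>0$.

Put $g(y)=W(1-|y|)$ and $U=\{1/2<|y|<1\}$. Fix $x\in U$, and set $e=x/|x|$, $\delta=1-|x|$ and $g_x(y)=W(1-e\cdot y)$. Then $\mathcal Lg_x(x)=0$, and $g_x$ and $g$ agree to first order at $x$. Hence
$$-\mathcal Lg(x)=\frac{(d-1)\sigma^2}{2|x|}W'(\delta)+\int(g_x-g)(x+z)\,\nu(dz).$$
The first term is $\lesssim\sigma$. The integrand lies between $0$ and $V(2|z|)$.

Now let $|z|=s\le1/8$, and let $\varphi$ be the angle between $z$ and $e$. Then $|x+z|-e\cdot(x+z)\le2s^2\sin^2\varphi$, so
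$$(g_x-g)(x+z)\le\int sW'(\delta-su)\,\mathbf 1_{\{\cos\varphi\le u\le\cos\varphi+2s\sin^2\varphi\}}\,du.$$
Throughout this interval of $u$ we have $1-u^2\ge\frac12\sin^2\varphi$. Integrating the derivative of $\arccos$ gives $|\varphi-\arccos u|\le3s$.

Under the uniform law on the sphere, $\varphi$ has a bounded density on $[0,\pi]$. The spherical average of $(g_x-g)(x+z)$ is therefore at most a constant times
$$s\int_{-1}^1sW'(\delta-su)\,du\le sV(2s).$$
By isotropy and (7.1), $-\mathcal Lg\le C/V(1)$ on $U$, uniformly in $\eta$.

Dynkin's formula now gives
$$V(\delta)\le g(x)\le V(\eta)+V(1+\eta)\,\mathbb P_x(|X_{\tau_U}|\le1/2)+\frac{C}{V(1)}\,\mathbb E_x\tau_U.$$
Let $\eta\to0$. Since $\mathbb E_y\tau_B\gtrsim V(1)^2$ for $|y|\le1/2$, the strong Markov property yields
$$\mathbb E_x\tau_B\ge\mathbb E_x\tau_U+cV(1)^2\,\mathbb P_x(|X_{\tau_U}|\le1/2)\gtrsim V(1)V(\delta).$$
For $|x|\le1/2$, the bound $\mathbb E_x\tau_B\gtrsim V(1)^2$ already suffices. ∎
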